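\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\Sg}{\mathfrak S}
\newcommand{\T}{\mathcal T}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\Symp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\per}{per}

\newtheorem{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
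\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Lifting arithmetic groups in genus two]{Lifting arithmetic groups to the mapping class group of genus two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, for every semisimple $\Q$-subgroup of $\Symp_4$, whether its group of integer points virtually lifts to the mapping class group $\Mod_2$. In real rank one, where the rigidity theorems of Hain and Farb--Masur do not apply, the Hodge class is the only obstruction.

The main case is that of the Bianchi groups. For the imaginary quadratic order $\OO_D$ of discriminant $D$, we prove that $\Mod_2\to\Symp_4(\Z)$ splits over $\SL_2(\OO_D)$ if and only if $D$ is odd. We also decide the question for every subgroup of finite index. In particular, the principal congruence subgroup of level two always lifts.

For odd $D$, the lift comes from a totally geodesic copy of the Bianchi orbifold inside the moduli space of smooth genus two curves. For every $D$, the level two subgroup of $\PSL_2(\OO_D)$ embeds in the pure braid group on five strands, and is therefore bi-orderable and residually torsion-free nilpotent.
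\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Which lattices in Lie groups occur in the mapping class group $\Mod_g$ of a closed surface? This question, which Farb tentatively attributes to Ivanov \cite[Section~2.2]{Farb}, has a sharper form in which the action on homology is prescribed. We say that a subgroup $\Gamma\subset\Symp_{2g}(\Z)$ \emph{lifts} if the symplectic representation
\[
\rho\colon\Mod_g\longrightarrow\Symp_{2g}(\Z)
\]
has a homomorphic section over $\Gamma$. It \emph{virtually lifts} if a subgroup of finite index lifts. The lifting problem asks which arithmetic subgroups do so. Hain \cite{Hain} studied it in connection with Oort's question on Shimura varieties in the Jacobian locus.

For irreducible lattices of higher rank the answer is negative, by Hain in the Hermitian case and by Farb and Masur \cite{FMa} in general. Hain's argument uses a vanishing theorem that fails in real rank one, and he leaves that case open. The groups that remain to be considered are the lattices in $\SO(n,1)$ and the cocompact lattices in $\SU(n,1)$; see \cite[Section~2.2]{Farb}.

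Many real hyperbolic lattices are known to embed in mapping class groups as abstract groups. Fibered $3$-manifold groups embed through the Birman exact sequence. Kent and Leininger \cite{KL} found a type-preserving embedding of the figure-eight knot group in the mapping class group of the thrice-punctured torus. Finite-index subgroups of Bianchi groups, and of all arithmetic lattices of simplest type, embed in right-angled Artin groups \cite{ALR,BHW,Chu}, and hence in $\Mod_g$ for large $g$ \cite{CW,Kob}. None of these constructions prescribes the action on homology. We know of no earlier example, in any genus, of a liftable arithmetic subgroup that is a lattice in $\SL_2(\C)$.

In this paper we solve the lifting problem in genus two. The classification for $g\ge3$, including the case of $\SU(n,1)$, remains open.

\medskip

Let $D<0$ be an integer with $D\equiv0,1\pmod 4$, and let $\OO_D\subset K=\Q(\sqrt D)$ be the order of discriminant $D$. The form
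\begin{equation}\label{eq:form}
\langle x,y\rangle=\Tr_{K/\Q}\left(\frac{\det(x,y)}{\sqrt D}\right)
\end{equation}
on $\OO_D^2\cong\Z^4$ is alternating and unimodular. It gives an embedding $\SL_2(\OO_D)\subset\Symp_4(\Z)$. We write $\Gamma_D(2)$ for the kernel of $\SL_2(\OO_D)\to\SL_2(\OO_D/2\OO_D)$.

\begin{introthm}[Corollary~\ref{cor:bianchi}]\label{thm:A}
Let $D$ be a negative discriminant.
\begin{enumerate}
\item The group $\SL_2(\OO_D)$ lifts to $\Mod_2$ if and only if $D$ is odd.
\item The group $\Gamma_D(2)$ lifts to $\Mod_2$ for every $D$.
\end{enumerate}
\end{introthm}

Both parts follow from Theorem~\ref{thm:criterion}, which gives a necessary and sufficient condition for any finite-index subgroup to lift. Thus $\Mod_2$ contains a finite-index subgroup of every non-uniform arithmetic Kleinian group, and genus two is the smallest possible. For $D=-3$ we obtain the figure-eight knot group itself.

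\medskip

The next theorem treats all semisimple subgroups. Let $\lambda\in H^2(\Symp_4(\Z);\Q)$ be the first Chern class of the Hodge bundle.

\begin{introthm}[Propositions~\ref{prop:rank-one} and~\ref{prop:rank-two}]\label{thm:B}
Let $G\subset\Symp_4$ be a connected semisimple $\Q$-subgroup with $G(\R)$ noncompact, and put $\Gamma=G(\Q)\cap\Symp_4(\Z)$.
\begin{enumerate}
\item If $G$ has real rank one, then $\Gamma$ virtually lifts if and only if $\lambda|_\Gamma=0$. This fails exactly when $\Gamma$ is the group of a compact Shimura curve.
\item If $G$ has real rank two, then $\Gamma$ virtually lifts if and only if $G=\Symp(A_\Q)\times\Symp(A'_\Q)$ for an orthogonal decomposition $\Z^4=A\oplus A'$ into sublattices of rank two.
\end{enumerate}
\end{introthm}

The negative statements in Theorem~\ref{thm:B} follow quickly from known results. The new point is that no further obstruction exists in rank one.

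\medskip

The lifts have a geometric origin. We regard the moduli space $\mathcal M_2$ of smooth curves as an open suborbifold of the moduli space $\mathcal A_2$ of principally polarized abelian surfaces, with its locally symmetric metric.

\begin{introthm}[Proposition~\ref{prop:geodesic}]\label{thm:C}
For odd $D$, the totally geodesic immersion $\SL_2(\OO_D)\backslash\mathbb H^3\to\mathcal A_2$ has image in $\mathcal M_2$. Consequently, $\mathcal M_2$ contains closed immersed totally geodesic surfaces from infinitely many commensurability classes. Their fundamental groups are undistorted in $\Mod_2$.
\end{introthm}

These surfaces are not holomorphic, since $\mathcal M_2$ is affine. Our last result passes from genus two to braid groups and to higher genus.

\begin{introthm}[Proposition~\ref{prop:braid}]\label{thm:D}
Let $D$ be any negative discriminant.
\begin{enumerate}
\item The group $\Gamma_D(2)/\{\pm1\}$ embeds in the pure braid group $P_5$. In particular, it is residually torsion-free nilpotent and bi-orderable.
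\item A subgroup of index two in $\Gamma_D(2)\subset\Symp_4(\Z)\subset\Symp_{2g}(\Z)$ lifts to $\Mod_g$ for every $g\ge2$.
\end{enumerate}
\end{introthm}

The two properties in (1) were known for some subgroup of finite index, through the embeddings in right-angled Artin groups cited above. Level two is optimal, because $\PSL_2(\OO_D)$ has torsion.

\medskip

We now describe the method. The complement of $\mathcal M_2$ in $\mathcal A_2$ is the locus of products of elliptic curves. Following Humbert, its preimage in Siegel space is an arrangement of hypersurfaces, indexed by the vectors of square $1$ in a lattice of signature $(3,2)$; see \cite[Chapter~IX]{vdG} and \cite{Kani}. A vector $\omega$ of square $D<0$ determines a copy of $\mathbb H^3$ in Siegel space. These copies are not new. They were studied by Nygaard \cite{Nyg} and by Goresky and Tai \cite{GT}, who interpret them as moduli of abelian surfaces with anti-holomorphic multiplication.

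A count of dimensions suggests that such a three-dimensional submanifold should meet the product locus along curves. In fact it meets only the hypersurfaces whose vectors are orthogonal to $\omega$. For odd $D$, a parity argument shows that there are none (Lemma~\ref{lem:parity}). For even $D$, the intersection is a union of disjoint planes. An invariant choice of sides of these planes lets us push $\mathbb H^3$ off the product locus (Lemma~\ref{lem:push}), much as one pushes a real vector space off a complexified hyperplane arrangement \cite{Sal}. A winding number shows that such a choice is also necessary.

\section{Preliminaries}\label{sec:prelim}

Let $\Sigma_2$ be a closed oriented surface of genus two, and let $H=H_1(\Sigma_2;\Z)$ with its intersection form $\langle\ ,\ \rangle$. The map $\rho\colon\Mod_2\to\Symp(H)$ is surjective. Its kernel is the Torelli group $\mathcal I$, which is torsion-free. We refer to \cite{Primer} for standard facts on mapping class groups.

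Put
\[
V=\{\alpha\in\End(H_\Q):\ \langle\alpha x,y\rangle=\langle x,\alpha y\rangle\text{ for all }x,y,\ \ \tr\alpha=0\},
\qquad(\alpha,\beta)=\tfrac14\tr(\alpha\beta).
\]
The symplectic group acts on $V$ by the isometries $g\cdot\alpha=g\alpha g^{-1}$. As a representation, $V\oplus\Q\cong\bigwedge^2H_\Q$.

\begin{lemma}\label{lem:clifford}
The space $V$ has signature $(3,2)$, and $\alpha\beta+\beta\alpha=2(\alpha,\beta)$ for all $\alpha,\beta\in V$.
\end{lemma}

\begin{proof}
In a symplectic basis, the elements of $V$ are the matrices
\begin{equation}\label{eq:blocks}
\alpha=\begin{pmatrix}P&xE\\ yE&{}^tP\end{pmatrix},\qquad
E=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad \tr P=0,\quad x,y\in\Q.
\end{equation}
Such a matrix satisfies $\alpha^2=-\det P-xy$. This quadratic form has signature $(3,2)$, and the identity follows by polarization.
\end{proof}

From now on we identify the scalar $\alpha^2$ with $(\alpha,\alpha)$.

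The Siegel space $\Sg$ is the set of $J\in\Symp(H_\R)$ such that $J^2=-1$ and the form $\langle x,Jy\rangle$ is positive definite. For $J\in\Sg$, put
\[
\Pi_J=\{\alpha\in V_\R:\ \alpha J=-J\alpha\}.
\]

\begin{lemma}\label{lem:planes}
The space $\Pi_J$ is a negative definite plane. Its orthogonal complement is positive definite and consists of the elements that commute with $J$. Left multiplication by $J$ makes $\Pi_J$ a complex line. The map $J\mapsto\Pi_J$ is an equivariant homeomorphism from $\Sg$ onto the space of negative definite planes in $V_\R$.
\end{lemma}

\begin{proof}
Conjugation by $J$ is an isometric involution of $V_\R$, so its two eigenspaces are orthogonal complements. An element commuting with $J$ is symmetric for $\langle x,Jy\rangle$, and an element anticommuting with $J$ is skew. Hence the first eigenspace is positive definite and the second is negative definite. Their dimensions are given by Lemma~\ref{lem:clifford}.

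If $\alpha\in\Pi_J$, then the adjoint of $J\alpha$ is $-\alpha J=J\alpha$. The element $J\alpha$ anticommutes with $J$, so it is traceless and lies in $\Pi_J$. Finally, $\Symp(H_\R)\to\SO^0(V_\R)$ is a double cover. So $\Symp(H_\R)$ acts transitively on both spaces, with maximal compact stabilizers.
\end{proof}

The lines $\Pi_J$ form an equivariant complex line bundle $\Pi$ on $\Sg$. Up to duality it is the determinant of the Hodge bundle, so $c_1(\Pi)=\pm\lambda$.

We next recall the integral structure. Put
\[
\Lambda=V\cap\bigl(\Z\cdot1+2\End(H)\bigr).
\]
If $\alpha=k+2\beta\in\Lambda$, then $\alpha^2$ is an integer congruent to $k^2$ modulo $4$. In particular, $\alpha^2\equiv k\pmod2$.

\begin{definition}
A \emph{splitting} is an element $\delta\in\Lambda$ with $\delta^2=1$. We put
\[
\Sg^\circ=\{J\in\Sg:\ \text{no splitting is orthogonal to }\Pi_J\}.
\]
\end{definition}

For a splitting $\delta$, the element $\pi=(1+\delta)/2$ is an integral self-adjoint idempotent of rank two. Thus splittings correspond to ordered orthogonal decompositions $H=A\oplus A'$ into sublattices of rank two, and $-\delta$ corresponds to the opposite order. By Lemma~\ref{lem:planes}, $\delta$ is orthogonal to $\Pi_J$ exactly when $J$ preserves $A_\R$ and $A'_\R$. So $\Sg\smallsetminus\Sg^\circ$ is the product locus.

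We need the following form of the Torelli theorem in genus two.

\begin{theorem}[Torelli, Weil \cite{Weil}; see Mess \cite{Mess}]\label{thm:torelli}
Let $\T$ be the Teichm\"uller space of $\Sigma_2$. The period map $\per\colon\T\to\Sg$ is $\rho$-equivariant and has image $\Sg^\circ$. The map $\T\to\Sg^\circ$ is a universal covering with deck group $\mathcal I$.
\end{theorem}

\begin{lemma}\label{lem:lifting}
Let $\Gamma\subset\Symp(H)$ act on a connected, simply connected manifold $X$. If there is a continuous equivariant map $f\colon X\to\Sg^\circ$, then $\Gamma$ lifts.
\end{lemma}

\begin{proof}
Lift $f$ to $F\colon X\to\T$. Let $\gamma\in\Gamma$ and $m\in\rho^{-1}(\gamma)$. Then $m\circ F$ and $F\circ\gamma$ both lift $f\circ\gamma$, so they differ by a unique element of $\mathcal I$. Hence there is a unique $s(\gamma)\in\rho^{-1}(\gamma)$ with $s(\gamma)\circ F=F\circ\gamma$. By uniqueness, $s$ is a homomorphism.
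\end{proof}

The following known results supply the obstructions in Section~\ref{sec:classification}.

\begin{theorem}\label{thm:known}\leavevmode
\begin{enumerate}
\item \textup{(Igusa \cite{Igusa})} We have $H^2(\Mod_2;\Q)=0$.
\item \textup{(Farb--Masur \cite{FMa})} Let $\Gamma$ be an irreducible lattice in a connected semisimple Lie group of real rank at least two, with finite center and no compact factors. Then every homomorphism $\Gamma\to\Mod_g$ has finite image.
\item \textup{(McCarthy; see \cite{Iva})} The centralizer of a pseudo-Anosov mapping class is virtually cyclic.
\end{enumerate}
\end{theorem}

\section{Bianchi groups and the product locus}\label{sec:bianchi}

\subsection{Bianchi groups}\label{subsec:bianchi}
In this section we fix $\omega\in\Lambda$ with $\omega^2=D<0$. Since $D\equiv0,1\pmod4$, we have $D\le-3$. Let $G_\omega$ be the centralizer of $\omega$ in the algebraic group $\Symp(H_\Q)$, and let $\Gamma_\omega$ be its centralizer in $\Symp(H)$.

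The space $H_\Q$ is two-dimensional over $K=\Q(\omega)$. As $\omega$ is self-adjoint, the intersection form is the trace of a unique alternating $K$-bilinear form. Therefore $G_\omega\cong\operatorname{Res}_{K/\Q}\SL_2$, and $\Gamma_\omega$ is a non-uniform lattice in $G_\omega(\R)\cong\SL_2(\C)$.

\begin{example}\label{ex:standard}
Identify $H$ with $\OO_D^2$, equipped with the form \eqref{eq:form}. Let $\omega$ be multiplication by $\sqrt D$. It is self-adjoint and traceless, and it lies in $\Lambda$ because $(D+\sqrt D)/2\in\OO_D$. In this case $\Gamma_\omega=\SL_2(\OO_D)$.
\end{example}

The space $\omega^\perp\subset V_\R$ has signature $(3,1)$. Let $X_\omega\cong\mathbb H^3$ be one sheet of the hyperboloid $\{\kappa\in\omega^\perp:\kappa^2=-1\}$. The connected group $G_\omega(\R)$ preserves it. By Lemma~\ref{lem:planes}, the formula
\begin{equation}\label{eq:embedding}
\kappa\longmapsto\R\omega\oplus\R\kappa
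\end{equation}
defines an equivariant embedding $X_\omega\to\Sg$. Its image is $\{J:\omega J=-J\omega\}$. This is the fixed set of the isometry $J\mapsto-\omega J\omega^{-1}$, so it is totally geodesic.

\subsection{Walls}
Every plane in \eqref{eq:embedding} contains $\omega$. So the only splittings that can be orthogonal to one of these planes are those in
\[
\mathcal R_\omega=\{\delta\in\Lambda:\ \delta^2=1,\ (\delta,\omega)=0\}.
\]
The next lemma restricts this set.

\begin{lemma}\label{lem:parity}
If $\delta$ is a splitting and $\alpha\in\Lambda$, then $(\delta,\alpha)$ is an integer and
\[
(\delta,\alpha)\equiv\alpha^2\pmod2.
\]
In particular, $\mathcal R_\omega$ is empty when $D$ is odd.
\end{lemma}

\begin{proof}
Write $\delta=2\pi-1$ and $\alpha=k+2\beta$, where $k\in\Z$ and $\beta\in\End(H)$ is self-adjoint. Then $\pi\beta\pi$ restricts to a self-adjoint endomorphism of the rank two symplectic lattice $\pi H$. Such an endomorphism is multiplication by an integer $m$. Hence $\tr(\pi\beta)=2m$. Since $\tr\alpha=0$, we get
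\[
(\delta,\alpha)=\tfrac12\tr(\pi\alpha)=\tfrac12(2k+4m)=k+2m.
\]
Finally, $k\equiv\alpha^2\pmod 2$.
\end{proof}

For $\delta\in\mathcal R_\omega$, the \emph{wall} $P_\delta=X_\omega\cap\delta^\perp$ is a hyperbolic plane. The number $(\delta,\kappa)$ is the hyperbolic sine of the signed distance from $\kappa$ to $P_\delta$.

\begin{lemma}\label{lem:walls}
The walls form a locally finite family. If $\delta'\ne\pm\delta$, then $P_\delta\cap P_{\delta'}=\emptyset$.
\end{lemma}

\begin{proof}
Let $\kappa$ range over a compact subset of $X_\omega$. The unit vectors of the positive definite spaces $\{\omega,\kappa\}^\perp$ form a compact set, which meets $\Lambda$ in finitely many points. This proves local finiteness.

If $\kappa\in P_\delta\cap P_{\delta'}$, then $\delta$ and $\delta'$ are unit vectors of $\{\omega,\kappa\}^\perp$. By Lemma~\ref{lem:parity}, $(\delta,\delta')$ is odd. The Cauchy--Schwarz inequality then forces $\delta'=\pm\delta$.
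\end{proof}

\subsection{The lifting criterion}
We say that $\gamma\in\Gamma_\omega$ \emph{reverses a wall} if $\gamma\cdot\delta=-\delta$ for some $\delta\in\mathcal R_\omega$.

\begin{theorem}\label{thm:criterion}
A subgroup $\Gamma\subset\Gamma_\omega$ of finite index lifts to $\Mod_2$ if and only if no element of $\Gamma$ reverses a wall.
\end{theorem}

We prepare the proof with three lemmas. The first gives sufficiency, and the other two are used for necessity.

\begin{lemma}\label{lem:push}
If no element of $\Gamma\subset\Gamma_\omega$ reverses a wall, then there is a continuous $\Gamma$-equivariant map $X_\omega\to\Sg^\circ$.
\end{lemma}

\begin{proof}
If $\mathcal R_\omega$ is empty, take the map \eqref{eq:embedding}. Otherwise, the hypothesis lets us choose a $\Gamma$-invariant subset $\mathcal R^+\subset\mathcal R_\omega$ containing exactly one element of each pair $\pm\delta$.

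For $\kappa\in X_\omega$, put $N_\kappa=\{\omega,\kappa\}^\perp$. The projection of $\delta\in\mathcal R^+$ to $N_\kappa$ is $\delta+(\delta,\kappa)\kappa$, which has square $1+(\delta,\kappa)^2$. Let $n_\delta(\kappa)$ be the unit vector in this direction. Let $d_1(\kappa)\le d_2(\kappa)$ be the distances from $\kappa$ to the nearest and the second nearest wall. Define
\[
v(\kappa)=\min\left\{\tfrac12,\ d_2(\kappa)-d_1(\kappa)\right\}n_\delta(\kappa)\in N_\kappa,
\]
where $\delta\in\mathcal R^+$ defines a nearest wall. The coefficient vanishes wherever the nearest wall is not unique. So, by Lemma~\ref{lem:walls}, the map $v$ is well defined, continuous and $\Gamma$-equivariant. On $P_\delta$ it is a nonzero multiple of $\delta$.

The vector $\omega+v(\kappa)$ is orthogonal to $\kappa$, and its square is at most $D+\frac14<0$. Hence
\[
f(\kappa)=\R\bigl(\omega+v(\kappa)\bigr)\oplus\R\kappa
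\]
is a negative definite plane, and $f\colon X_\omega\to\Sg$ is continuous and equivariant.

Suppose that a splitting $\delta$ is orthogonal to $f(\kappa)$. Put $m=(\delta,\omega)$, which is an integer by Lemma~\ref{lem:parity}. Since $(\delta,\kappa)=0$, we can write
\[
\delta=\frac mD\,\omega+\delta_0,\qquad \delta_0\in N_\kappa,\qquad \delta_0^2=1+\frac{m^2}{|D|}.
\]
Orthogonality to $\omega+v(\kappa)$ means that $m=-(\delta_0,v(\kappa))$. By the Cauchy--Schwarz inequality,
\[
m^2\le\frac14\left(1+\frac{m^2}{3}\right),
\]
so $m=0$. Then $\delta\in\mathcal R_\omega$, $\kappa\in P_\delta$ and $(\delta,v(\kappa))=0$. This is impossible, because $v(\kappa)$ is a nonzero multiple of $\delta$. Thus $f$ takes values in $\Sg^\circ$.
\end{proof}

For the converse we introduce a family of functions on $\Sg$. Let $p_J\colon V_\R\to\Pi_J$ be the orthogonal projection. Its kernel is positive definite, so $p_J(\omega)\ne0$. For $\eta\in\omega^\perp$, define $u_\eta(J)\in\C$ by the equation
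\[
p_J(\eta)=u_\eta(J)\,p_J(\omega)
\]
in the complex line $\Pi_J$. The number $u_\eta(J)$ is continuous in $(\eta,J)$ and $\R$-linear in $\eta$. It satisfies
\begin{equation}\label{eq:equivariance}
u_\eta(g\cdot J)=u_{g^{-1}\cdot\eta}(J)\qquad(g\in\Gamma_\omega).
\end{equation}
If $\delta\in\mathcal R_\omega$, then $u_\delta$ has no zero on $\Sg^\circ$.

\begin{lemma}\label{lem:nonreal}
Let $Z\subset\Sg$ be compact and let $\kappa_0\in X_\omega$. There is $r>0$ such that $u_\eta(J)\notin\R$ for all $J\in Z$ and all $\eta\in\omega^\perp$ with $\eta^2=1$ and $(\eta,\kappa_0)\ge r$.
\end{lemma}

\begin{proof}
Otherwise there are $J_n\in Z$ and $\eta_n\in\omega^\perp$ with $\eta_n^2=1$, $r_n=(\eta_n,\kappa_0)\to\infty$ and $u_{\eta_n}(J_n)\in\R$. We have $\eta_n/r_n=-\kappa_0+w_n$, where $w_n\in\{\omega,\kappa_0\}^\perp$ has square $1+r_n^{-2}$. After passing to a subsequence, $J_n$ converges to some $J$, and $\eta_n/r_n$ converges to a nonzero $\nu\in\omega^\perp$ with $\nu^2=0$.

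The number $t=u_\nu(J)$ is real. So the nonzero vector $\nu-t\omega$ lies in the positive definite space $\ker p_J$. But its square is $t^2D\le0$, a contradiction.
\end{proof}

Choose a $\Gamma_\omega$-invariant, locally finite family of open horoballs with disjoint closures, one at each cusp of $\Gamma_\omega$. Let $X^0\subset X_\omega$ be the complement of their union. Every finite-index subgroup of $\Gamma_\omega$ acts cocompactly on $X^0$.

\begin{lemma}\label{lem:connected}
Let $\delta\in\mathcal R_\omega$ and $R>0$, and put $U=\{\kappa\in X_\omega:(\delta,\kappa)\ge\sinh R\}$. Then $U\cap X^0$ is nonempty and path connected.
\end{lemma}

\begin{proof}
The set $U$ is path connected and is not contained in a horoball, so it meets $X^0$. In the ball model, $U$ is the part of $\mathbb H^3$ on one side of a round sphere or plane. A horosphere is a round sphere minus a point. Its intersection with $U$ is therefore a closed spherical cap, possibly degenerate, minus at most one point. This set is empty or path connected.

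Join two points of $U\cap X^0$ by a path in $U$. The path meets finitely many of the horoballs. For each of them in turn, replace the part between the first and the last visit to its closure by a path in the intersection of its horosphere with $U$. The resulting path lies in $U\cap X^0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
If no element of $\Gamma$ reverses a wall, then $\Gamma$ lifts by Lemmas~\ref{lem:push} and~\ref{lem:lifting}.

Conversely, suppose that $s\colon\Gamma\to\Mod_2$ is a lift, and that $\gamma\cdot\delta=-\delta$ for some $\gamma\in\Gamma$ and $\delta\in\mathcal R_\omega$. The function $u_\delta\circ\per$ has no zero on the simply connected space $\T$. So it has a continuous argument $\theta\colon\T\to\R$. By \eqref{eq:equivariance}, $u_\delta(\gamma\cdot J)=-u_\delta(J)$. Hence $\theta\circ s(\gamma)-\theta$ is a constant odd multiple of $\pi$, and
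\begin{equation}\label{eq:winding}
\bigl|\theta(s(\gamma)^2t)-\theta(t)\bigr|\ge2\pi\qquad\text{for every }t\in\T.
\end{equation}
We will contradict this by joining some $t$ to $s(\gamma)^2t$ along a path on which $u_\delta\circ\per$ is never real.

Fix $\kappa_0\in X^0$, and choose $\ell>0$ such that $X^0$ lies within distance $\ell$ of $\Gamma\cdot\kappa_0$. The set
\[
S=\{g\in\Gamma:\ d(\kappa_0,g\cdot\kappa_0)\le2\ell+1\}
\]
is finite. Fix $t_0\in\T$, and for each $g\in S$ choose a path $c_g$ in $\T$ from $t_0$ to $s(g)t_0$. Let $Z\subset\Sg$ be the union of the images of these paths under $\per$. Take $r$ as in Lemma~\ref{lem:nonreal}, and choose $R$ with $\sinh(R-\ell)\ge r$.

Let $U$ be as in Lemma~\ref{lem:connected}, and let $x\in U\cap X^0$. Since $\gamma^2$ fixes $\delta$, the point $\gamma^2\cdot x$ also lies in $U\cap X^0$. By that lemma, there are points
\[
x=x_0,\ x_1,\ \dots,\ x_n=\gamma^2\cdot x\qquad(n\ge1)
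\]
of $U\cap X^0$ with $d(x_i,x_{i+1})\le1$. Choose $g_i\in\Gamma$ with $d(g_i\cdot\kappa_0,x_i)\le\ell$ and $g_n=\gamma^2g_0$. Then $h_i=g_i^{-1}g_{i+1}$ lies in $S$. The paths $s(g_i)c_{h_i}$ concatenate to a path from $t=s(g_0)t_0$ to $s(\gamma)^2t$.

On the $i$th piece, $u_\delta\circ\per$ takes values of the form $u_\delta(g_i\cdot J)=u_{g_i^{-1}\cdot\delta}(J)$ with $J\in Z$. Moreover,
\[
(g_i^{-1}\cdot\delta,\kappa_0)=(\delta,g_i\cdot\kappa_0)\ge\sinh(R-\ell)\ge r.
\]
By Lemma~\ref{lem:nonreal}, none of these values is real. So $\theta$ changes by less than $\pi$ along the whole path, which contradicts \eqref{eq:winding}.
\end{proof}

\begin{corollary}\label{cor:bianchi}\leavevmode
\begin{enumerate}
\item If $D$ is odd, then $\Gamma_\omega$ lifts.
\item For every $D$, the subgroup of $\Gamma_\omega$ acting trivially on $H/2H$ lifts.
\item If $D$ is even, then $\SL_2(\OO_D)$ does not lift.
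\end{enumerate}
In particular, Theorem~\ref{thm:A} holds.
\end{corollary}

\begin{proof}
For odd $D$ there are no walls, by Lemma~\ref{lem:parity}. This gives (1).

If $\gamma\cdot\delta=-\delta$, then $\gamma$ exchanges the two summands of the decomposition $H=A\oplus A'$ defined by $\delta$. So $\gamma$ acts nontrivially on $H/2H$. This gives (2).

For (3), use Example~\ref{ex:standard} and write $\OO_D=\Z\oplus\Z\tau$ with $\tau=\sqrt D/2$. Then $\langle x,y\rangle$ is the coefficient of $\tau$ in $\det(x,y)$. Hence $\OO_D^2$ is the orthogonal direct sum of
\[
A=\Z\times\Z\tau\qquad\text{and}\qquad A'=\Z\tau\times\Z.
\]
The corresponding splitting is $\delta(x_1,x_2)=(\bar x_1,-\bar x_2)$. It anticommutes with $\omega$, so $\delta\in\mathcal R_\omega$ by Lemma~\ref{lem:clifford}. The element $(x_1,x_2)\mapsto(x_2,-x_1)$ of $\SL_2(\OO_D)$ exchanges $A$ and $A'$, and therefore reverses a wall.
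\end{proof}

\section{Classification of liftable arithmetic groups}\label{sec:classification}

Let $G\subset\Symp(H_\Q)$ be a connected semisimple $\Q$-subgroup with $G(\R)$ noncompact, and put $\Gamma=G(\Q)\cap\Symp(H)$. We begin by sorting such groups according to the space $V^G$ of invariants.

\begin{lemma}\label{lem:list}
Exactly one of the following holds.
\begin{enumerate}
\item[(a)] $G=\Symp(H_\Q)$.
\item[(b)] $G$ is the centralizer of some $\alpha\in\Lambda$ with $\alpha^2>0$.
\item[(c)] $G=G_\omega$ for some $\omega\in\Lambda$ with $\omega^2<0$.
\item[(d)] $G\cong\SL_2$ over $\Q$.
\item[(e)] $G$ is an anisotropic $\Q$-form of $\SL_2$, and $V^G$ has signature $(1,1)$.
\item[(f)] $G$ is an anisotropic $\Q$-form of $\SL_2$, and $V^G$ has signature $(2,0)$.
\end{enumerate}
The real rank is two in cases \textup{(a)} and \textup{(b)}, and one in the other cases.
\end{lemma}

\begin{proof}
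Let $W$ be the standard representation of $\SL_2(\C)$. A proper nontrivial connected semisimple subgroup of $\Symp_4(\C)$ is of one of two kinds. Either it is $\SL_2\times\SL_2$, acting on two orthogonal planes, or it is $\SL_2$, acting through $W\oplus\C^2$, $W\oplus W$ or $\operatorname{Sym}^3W$.

If $G_\C=\SL_2\times\SL_2$, then $V^G$ is a nondegenerate line. The centralizer of a generator $\alpha\in\Lambda$ is connected of dimension six, so it equals $G$. This gives (b) or (c).

Now let $G$ be an anisotropic form of $\SL_2$. The isotypic components of a rational representation of $G$ are defined over $\Q$. So $W$ cannot occur in such a representation with multiplicity one, for this would give a $\Q$-isomorphism $G\cong\SL_2$. Applied to $H_\Q$, this excludes $W\oplus\C^2$. Applied to $H_\Q\otimes\operatorname{Lie}G$, it excludes $\operatorname{Sym}^3W$. Thus
\[
H_\C\cong W\oplus W,\qquad V_\C\cong\operatorname{Sym}^2W\oplus\C^2,
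\]
and $V^G$ is a nondegenerate plane. Its orthogonal complement is indefinite, because $G(\R)$ is noncompact. So $V^G$ is not negative definite.
\end{proof}

In case (f), the points of $\Sg$ that commute with $V^G$ parametrize abelian surfaces with multiplication by the quaternion algebra generated by $V^G$. Their quotient by $\Gamma$ is the compact Shimura curve of Theorem~\ref{thm:B}.

\subsection{Real rank one}

\begin{proposition}\label{prop:rank-one}
In cases \textup{(c)}, \textup{(d)} and \textup{(e)}, the group $\Gamma$ virtually lifts and $\lambda|_\Gamma=0$. In case \textup{(f)}, it does not virtually lift and $\lambda|_\Gamma\ne0$.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:known}(1), we have $\rho^*\lambda=0$. So $\lambda$ vanishes on every subgroup that lifts. Restriction to a finite-index subgroup is injective in rational cohomology, so $\lambda$ also vanishes on every subgroup that virtually lifts.

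In cases (c) and (e), the space $V^G$ contains some $\omega\in\Lambda$ of negative square. Then $\Gamma\subset\Gamma_\omega$, and $\Gamma$ virtually lifts by Corollary~\ref{cor:bianchi}(2). In case (d), the group $\Gamma$ is virtually free. Free subgroups lift because $\rho$ is surjective.

In case (f), the space $L=(V^G)^\perp_\R$ has signature $(1,2)$. Let $Y$ be a sheet of the hyperboloid $\{y\in L:y^2=1\}$. The map $y\mapsto y^\perp\cap L$ embeds $Y$ equivariantly in $\Sg$, and pulls $\Pi$ back to the tangent bundle of $Y$. Let $\Gamma'\subset\Gamma$ be torsion-free of finite index. Since $G$ is anisotropic, $\Gamma'\backslash Y$ is a closed oriented hyperbolic surface. The class $\lambda$ evaluates on it to $\pm\chi(\Gamma'\backslash Y)\ne0$.
\end{proof}

\subsection{Real rank two}

\begin{proposition}\label{prop:rank-two}
In cases \textup{(a)} and \textup{(b)}, the group $\Gamma$ virtually lifts if and only if $G$ is the centralizer of a splitting.
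\end{proposition}

\begin{proof}
In case (a), and in case (b) when $\alpha^2$ is not a square, $\Gamma$ is an irreducible lattice of real rank two. It does not virtually lift, by Theorem~\ref{thm:known}(2). In the remaining case,
\[
G=\SL(W_1)\times\SL(W_2),
\]
where $W_1,W_2\subset H_\Q$ are the eigenspaces of $\alpha$.

Suppose that $G$ is the centralizer of a splitting. This splitting is induced by a curve that cuts $\Sigma_2$ into two one-holed tori. Choose a free subgroup of finite index in each group $\SL(W_i\cap H)$, and lift it to mapping classes supported on the corresponding torus. The two lifts commute, so their product lifts a finite-index subgroup of $\Gamma$.

Conversely, let $s$ be a lift of a finite-index subgroup $\Gamma'\subset\Gamma$. Choose $g_i\in\Gamma'\cap\SL(W_i)$ with real eigenvalues $\mu_i^{\pm1}$ on $W_i$, where $1<\mu_1<\mu_2$, and put $g=g_1g_2$. The class $s(g)$ has infinite order, and its centralizer contains $\Z^2$. By Theorem~\ref{thm:known}(3), it is reducible. So some power $s(g)^k$ with $k\geq1$ fixes an oriented essential simple closed curve.

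No eigenvalue of $g$ is a root of unity, so this curve is separating. It gives an orthogonal decomposition $H=A\oplus A'$ whose summands are invariant under $g^k$. On each summand the two eigenvalues of $g^k$ are inverse to each other. The four eigenvalues are distinct, so $\{A_\Q,A'_\Q\}=\{W_1,W_2\}$.
\end{proof}

Together, Propositions~\ref{prop:rank-one} and~\ref{prop:rank-two} prove Theorem~\ref{thm:B}.

\section{Geodesic submanifolds and braid groups}\label{sec:applications}

\subsection{Totally geodesic submanifolds}
By Theorem~\ref{thm:torelli}, the orbifold $\mathcal M_2$ is the open subset $\Symp(H)\backslash\Sg^\circ$ of $\mathcal A_2=\Symp(H)\backslash\Sg$.

\begin{proposition}\label{prop:geodesic}
If $D$ is odd, then \eqref{eq:embedding} induces a totally geodesic immersion $\Gamma_\omega\backslash X_\omega\to\mathcal M_2$. Its image contains closed totally geodesic surfaces from infinitely many commensurability classes. Their fundamental groups embed in $\Mod_2$ as undistorted subgroups.
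\end{proposition}

\begin{proof}
The embedding \eqref{eq:embedding} is totally geodesic by Subsection~\ref{subsec:bianchi}. Its image lies in $\Sg^\circ$ by Lemma~\ref{lem:parity}.

Identify $H_\Q$ with $K^2$, and let $p$ be an odd prime that is inert in $K$. The stabilizer in $\Gamma_\omega$ of the Hermitian form $|z_1|^2-p|z_2|^2$ is an arithmetic Fuchsian group with quaternion algebra $(D,p)_\Q$; see \cite[Section~9.6]{MR}. This algebra is ramified at $p$, so the group is cocompact. Each algebra is ramified at finitely many primes, so infinitely many commensurability classes occur.

Let $\Phi$ be a torsion-free subgroup of finite index in one of these groups. It acts cocompactly on a totally geodesic plane in $\Sg$. So its orbit map to $\Sg$ is a quasi-isometric embedding. This orbit map factors through the lift $\Phi\to\Mod_2$, and the orbit map $\Mod_2\to\Sg$ is Lipschitz. Hence the lift is a quasi-isometric embedding.
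\end{proof}

The period matrices of these curves can be written down explicitly.

\begin{example}
Let $Q=\left(\begin{smallmatrix}2a&b\\ b&2c\end{smallmatrix}\right)$ be positive definite, with $a,b,c\in\Z$ and $b$ odd. In \eqref{eq:blocks}, take $P=QE$ and $x=y=0$. This gives $\omega\in\Lambda$ with $\omega^2=D=b^2-4ac$. On the Siegel upper half-space, the involution $J\mapsto-\omega J\omega^{-1}$ is $Z\mapsto D^{-1}P\,\overline Z\,{}^tP$. Its fixed set is
\[
\{X+itQ:\ t>0,\ X\text{ real symmetric},\ \tr(Q^{-1}X)=0\}.
\]
Every matrix in this set is therefore the period matrix of a smooth curve of genus two.
\end{example}

\subsection{Braid groups and higher genus}
Let $\iota\in\Mod_2$ be the hyperelliptic involution. It is central, and $\rho(\iota)=-1$. By the Birman--Hilden theorem, $\Mod_2/\langle\iota\rangle$ is the mapping class group of the sphere with six marked points. The action on $H/2H$ factors through a faithful action of the symmetric group on these points. So the classes that act trivially on $H/2H$ map to the pure mapping class group $\PMod_{0,6}$. Capping off a disk with five marked points by a disk with one marked point gives a split surjection $P_5\to\PMod_{0,6}$. See \cite[Sections~9.3 and~9.4]{Primer}.

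\begin{proposition}\label{prop:braid}
For every negative discriminant $D$, the group $\Gamma_D(2)/\{\pm1\}$ embeds in $P_5$. It is residually torsion-free nilpotent and bi-orderable. A subgroup of index two in $\Gamma_D(2)$ lifts to $\Mod_g$ for every $g\ge2$.
\end{proposition}

\begin{proof}
Let $s\colon\Gamma_D(2)\to\Mod_2$ be a lift given by Corollary~\ref{cor:bianchi}. The element $s(-1)\iota$ lies in $\mathcal I$ and has finite order, so $s(-1)=\iota$. Hence $s$ induces an embedding of $\Gamma_D(2)/\{\pm1\}$ in $\PMod_{0,6}$. Composing with a section of $P_5\to\PMod_{0,6}$ gives the embedding in $P_5$. Pure braid groups are residually torsion-free nilpotent \cite{FR}. This property passes to subgroups and implies bi-orderability.

The double cover of a disk branched at five points is the surface $\Sigma_2^1$ of genus two with one boundary component. Lifting braids to this cover gives a homomorphism
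\[
j\colon\Gamma_D(2)\longrightarrow P_5\longrightarrow\Mod(\Sigma_2^1).
\]
After capping off the boundary, $j(\gamma)$ and $s(\gamma)$ have the same image in $\PMod_{0,6}$. So $j(\gamma)$ acts on $H$ by $\varepsilon(\gamma)\gamma$, where $\varepsilon\colon\Gamma_D(2)\to\{\pm1\}$ is a homomorphism. Since $j(-1)=1$, we have $\varepsilon(-1)=-1$, and $\ker\varepsilon$ has index two. Embed $\Sigma_2^1$ in a closed surface of genus $g$ and extend mapping classes by the identity. Then $j$ gives a lift of $\ker\varepsilon\subset\Symp_4(\Z)\subset\Symp_{2g}(\Z)$.
\end{proof}

\begin{remark}
For odd $D$, the argument of the first paragraph applies to a lift of the whole group $\SL_2(\OO_D)$. It embeds $\PSL_2(\OO_D)$ in the mapping class group of the sphere with six marked points.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ALR} I.~Agol, D.~D. Long and A.~W. Reid, \emph{The Bianchi groups are separable on geometrically finite subgroups}, Ann. of Math. (2) \textbf{153} (2001), 599--621.

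\bibitem{BHW} N.~Bergeron, F.~Haglund and D.~T. Wise, \emph{Hyperplane sections in arithmetic hyperbolic manifolds}, J. Lond. Math. Soc. (2) \textbf{83} (2011), 431--448.

\bibitem{Chu} M.~Chu, \emph{Special subgroups of Bianchi groups}, Michigan Math. J. \textbf{68} (2019).

\bibitem{CW} J.~Crisp and B.~Wiest, \emph{Embeddings of graph braid and surface groups in right-angled Artin groups and braid groups}, Algebr. Geom. Topol. \textbf{4} (2004), 439--472.

\bibitem{FR} M.~Falk and R.~Randell, \emph{Pure braid groups and products of free groups}, in: Braids, Contemp. Math. \textbf{78}, Amer. Math. Soc., 1988, 217--228.

\bibitem{Farb} B.~Farb, \emph{Some problems on mapping class groups and moduli space}, in: Problems on mapping class groups and related topics, Proc. Sympos. Pure Math. \textbf{74}, Amer. Math. Soc., 2006; arXiv:math/0606432.

\bibitem{Primer} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton Univ. Press, 2012.

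\bibitem{FMa} B.~Farb and H.~Masur, \emph{Superrigidity and mapping class groups}, Topology \textbf{37} (1998), 1169--1176.

\bibitem{vdG} G.~van der Geer, \emph{Hilbert modular surfaces}, Springer, 1988.

\bibitem{GT} M.~Goresky and Y.~S. Tai, \emph{Anti-holomorphic multiplication and a real algebraic modular variety}, J. Differential Geom. \textbf{65} (2003), 513--560.

\bibitem{Hain} R.~Hain, \emph{Locally symmetric families of curves and Jacobians}, in: Moduli of curves and abelian varieties, Aspects Math. \textbf{E33}, Vieweg, 1999; arXiv:math/9803028.

\bibitem{Igusa} J.~Igusa, \emph{Arithmetic variety of moduli for genus two}, Ann. of Math. (2) \textbf{72} (1960), 612--649.

\bibitem{Iva} N.~V. Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, Transl. Math. Monogr. \textbf{115}, Amer. Math. Soc., 1992.

\bibitem{Kani} E.~Kani, \emph{Elliptic curves on abelian surfaces}, Manuscripta Math. \textbf{84} (1994), 199--223.

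\bibitem{KL} A.~E. Kent and C.~J. Leininger, \emph{Atoroidal surface bundles}, preprint, 2024.

\bibitem{Kob} T.~Koberda, \emph{Right-angled Artin groups and a generalized isomorphism problem for finitely generated subgroups of mapping class groups}, Geom. Funct. Anal. \textbf{22} (2012), 1541--1590.

\bibitem{MR} C.~Maclachlan and A.~W. Reid, \emph{The arithmetic of hyperbolic 3-manifolds}, Grad. Texts in Math. \textbf{219}, Springer, 2003.

\bibitem{Mess} G.~Mess, \emph{The Torelli groups for genus 2 and 3 surfaces}, Topology \textbf{31} (1992), 775--790.

\bibitem{Nyg} N.~O. Nygaard, \emph{Construction of some classes in the cohomology of Siegel modular threefolds}, Compositio Math. \textbf{97} (1995), 173--186.

\bibitem{Sal} M.~Salvetti, \emph{Topology of the complement of real hyperplanes in $\C^N$}, Invent. Math. \textbf{88} (1987), 603--618.

\bibitem{Weil} A.~Weil, \emph{Zum Beweis des Torellischen Satzes}, Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. IIa (1957), 33--53.

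\end{thebibliography}

\end{document}
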